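\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\title{Higher bifurcation currents and the genus of periodic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pu}{{\mathbb{P}^1}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\tbif}{T_{\mathrm{bif}}}
\newcommand{\mubif}{\mu_{\mathrm{bif}}}
\newcommand{\gen}{\mathsf{g}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\slope}{slope}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
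\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\begin{abstract}
In a $(k+1)$-dimensional algebraic family of rational maps of degree $d$, asking $k$ marked points to reach $k$ marked targets after $n_1,\ldots,n_k$ iterations defines a curve. We show that its genus is asymptotic to $\frac12 nd^n\int T_1\wedge\cdots\wedge T_k\wedge T_{\mathrm{bif}}$, where $n=\sum n_i$ and the $T_i$ are the bifurcation currents of the marked points. This determines the growth of the genus of the curves $\mathrm{Per}_n(0)$ of quadratic rational maps, and of the dynatomic curves of any one-parameter family with bifurcations.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(f_\la)_{\la\in\La}$ be an algebraic family of rational maps of degree $d\geq2$ on $\pu(\cc)$. Periodicity conditions give rise to algebraic curves. Two classical examples are the curve $\Per_n(0)$ of quadratic rational maps with a critical point of period $n$ \cite{milnor}, and the dynatomic curve of a one-parameter family, which parameterizes its points of period $n$. These curves have degree of order $d^n$. How fast does their genus grow?

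The answer is known for some families of polynomials. The genus of the dynatomic curves of $z^d+c$ was computed by Bousch \cite{bousch} and Morton \cite{morton}. For cubic polynomials with a periodic critical point, Dujardin \cite{cubic} showed that the genus grows faster than $3^n$, and Bonifant, Kiwi and Milnor \cite{bkm} found the Euler characteristic of the affine curve. The curves $\Per_n(0)$ have been studied in low periods (see \cite{stimson,rs}), but to our knowledge the growth of their genus has not been determined. For general one-parameter families other than flexible Latt\`es families, Ji and Xie \cite{jx} recently proved that the genus of dynatomic curves is superlinear in their degree.

We obtain an asymptotic formula covering all these situations. Let $\La$ be a smooth irreducible quasi-projective variety of dimension $k+1\geq2$, and let $a_1,\ldots,a_k$ and $b_1,\ldots,b_k$ be morphisms $\La\to\pu$. For $\bn=(n_1,\ldots,n_k)$, put $n=n_1+\cdots+n_k$, and let $C_\bn$ be the union of the one-dimensional irreducible components of
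$$\{\la\in\La,\ f_\la^{n_i}(a_i(\la))=b_i(\la)\text{ for }1\leq i\leq k\}.$$
The \emph{genus} $\gen(C)$ of a curve $C$ is the sum of the geometric genera of its irreducible components. We say that $b_i$ is \emph{persistently postcritical} if, for some $l\geq1$, $b_i(\la)$ is a critical value of $f_\la^l$ for every $\la$. Let $T_i$ be the bifurcation current of $a_i$, let $\tbif$ be that of the family, and set
$$\mu=T_1\wedge\cdots\wedge T_k\wedge\tbif .$$
Throughout, $\bn\to\infty$ means that $n\to\infty$ while the ratios $n_i/n$ stay bounded away from $0$.

\begin{thm}\label{thm:main}
Assume that no $b_i$ is persistently postcritical. Then $\mu$ has finite mass, and
$$\lim_{\bn\to\infty}\frac{\gen(C_\bn)}{nd^n}=\frac12\,\mu(\La).$$
\end{thm}

For quadratic rational maps, the mass of $\mu$ is known from the work of Kiwi and Rees \cite{kr} and of Gauthier, Okuyama and Vigny \cite{gov}. Writing $\phi$ for Euler's function, we get the following.

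\begin{cor}\label{cor:per}
As $n\to\infty$,
$$\gen(\Per_n(0))\sim\Big(\frac16-\frac1{16}\sum_{q\geq1}\frac{\phi(q)}{(2^q-1)^2}\Big)\,n2^n .$$
The constant is approximately $0.0938$.
\end{cor}

\begin{cor}\label{cor:dynatomic}
Let $(f_t)$ be an algebraic family of degree $d$ over a smooth irreducible curve $B$. Let $Y_n\subset B\times\pu$ be the curve whose general point $(t,z)$ is such that $z$ has exact period $n$ under $f_t$. Then
$$\lim_{n\to\infty}\frac{\gen(Y_n)}{nd^n}=\frac12\int_B\tbif .$$
The limit is positive unless the family is isotrivial or consists of flexible Latt\`es maps.
\end{cor}

We neither use nor prove irreducibility. Thus Corollary \ref{cor:dynatomic} gives the precise rate for the whole dynatomic curve, whereas the theorem of \cite{jx} also applies to individual components.

The measure $\mu$ also tells where the genus is created. Suppose that $\La$ is a closed subvariety of $\cc^N$, and let $\ell$ be a linear form which is nonconstant on each component of $C_\bn$. Let $R_\bn(\ell)$ be the ramification divisor of $\ell$ on the normalization of $C_\bn$, viewed as a measure on $\La$.

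\begin{thm}\label{thm:local}
Under the assumption of Theorem \ref{thm:main}, for almost every $\ell$ the measures $(nd^n)^{-1}R_\bn(\ell)$ converge weakly to $\mu$ as $\bn\to\infty$.
\end{thm}

The proof of the lower bound for the genus is similar in outline to the argument behind Dujardin's description of the supports of higher bifurcation currents \cite[\S4]{supports}. One first spreads each target into a measure with bounded potential, so that the pullback under the post-critical map is close to a product of bifurcation currents. One then shows that typical intersections are transverse, and uses transversality to move back to the desired targets. In \cite{supports} the measure lives on a hyperbolic Cantor set. Here it lives on an exponentially small disk, and inverse branches take the place of the holomorphic motion.

We apply this to $k+1$ conditions, obtained by cutting one of the $k$ orbits at a time when it is required to hit a critical point. Near a typical solution $C_\bn$ is shaped like a very narrow parabola, on which $\ell$ has a critical point. There are about $d^n\mu(\La)$ solutions for each cut, and $n$ places to cut. For the matching upper bound we count the poles of a vector field tangent to the curve, as is done for cubic polynomials in \cite{bkm}.

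\medskip

Notation is set up in \S\ref{sec:prel}, and the upper bound is proved in \S\ref{sec:upper}. The quantitative transversality theorem is in \S\ref{sec:transversality}. We deduce Theorems \ref{thm:main} and \ref{thm:local} in \S\ref{sec:main}. In \S\ref{sec:examples} we prove the corollaries and treat polynomials and rational maps of arbitrary degree.

\section{Preliminaries}\label{sec:prel}

We refer to \cite{demailly} for pluripotential theory, and to \cite{demarco,bb,df} for bifurcation currents. We put $dd^c=\frac i\pi\partial\overline\partial$, so that the Fubini--Study form $\omega=dd^c\log\norm Z$ has mass $1$ on $\pu$. Derivatives are measured in the spherical metric, and $f^\#$ is the norm of the derivative of $f_\la$ with respect to $z$. For a marked point $a:\La\to\pu$ we write $a_s(\la)=f^s_\la(a(\la))$. A property holds \emph{persistently} if it holds for every parameter.

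Locally on $\La$, lift $f_\la$ to a homogeneous polynomial map $F_\la$ of $\cc^2$, and lift $a$ to a map $\tilde a$ with values in $\cc^2\setminus\{0\}$. Put $\tilde a_s=F^s(\tilde a)$. The Green function $G(\la,Z)=\lim d^{-s}\log\norm{F_\la^s(Z)}$ is continuous and psh, and $G\circ F=d\,G$. The function $G_0=G-\log\norm Z$ descends to $\La\times\pu$. The slices of the current $\hT=\omega+dd^cG_0$ are the measures of maximal entropy $\mu_\la$.

The bifurcation current of $a$ is $T_a=dd^cG(\la,\tilde a)$. We have $T_{a_s}=d^sT_a$, so $T_a=0$ if $a$ is persistently preperiodic. Since $\log\norm{\tilde a_s}=d^sG(\la,\tilde a)-G_0(\la,a_s)$, we also have, locally uniformly,
\begin{equation}\label{eq:pot}
d^{-s}a_s^*\omega=T_a+dd^c\big(O(d^{-s})\big).
\end{equation}
As $\omega^2=0$, it follows that $T_a\wedge T_a=0$. Likewise $\hT\wedge\hT=0$.

The Lyapunov exponent $L(\la)=\int\log f^\#\,d\mu_\la$ is positive, continuous and psh, and $\tbif=dd^cL$. If the critical points $c$ are marked, with local degrees $e_c$, DeMarco's formula reads
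\begin{equation}\label{eq:demarco}
\tbif=\sum_c(e_c-1)T_c.
\end{equation}
All these currents have continuous potentials, so their products give no mass to proper analytic subsets. We will also use the identity
\begin{equation}\label{eq:jac}
(f^q)^\#=d^{-q}\abs{\Jac F^q(Z)}\,\norm Z^2\,\norm{F^q(Z)}^{-2}.
\end{equation}

\begin{lem}\label{lem:transfer}
Let $\chi$ be a test function on a ball $U\subset\cc^{k+1}$. Let $R$ be a product of $k$ positive closed $(1,1)$-currents with continuous potentials bounded by $C_0$. Let $u$ be the difference of two continuous psh functions bounded by $B$, and let $w$ be a difference of continuous psh functions. Then
$$\Big|\int\chi u\,dd^cw\wedge R\Big|\leq C(\chi,C_0)\,B\norm w_{L^\infty}.$$
\end{lem}

\begin{proof}
If $v$ is psh and bounded by $B$, the Chern--Levine--Nirenberg inequalities bound the masses of $dd^cv\wedge R$ and $dv\wedge d^cv\wedge R$ on $\supp\chi$ by $CB$ and $CB^2$. By the Cauchy--Schwarz inequality, $dd^c(\chi u)\wedge R$ has mass at most $CB$. Now integrate by parts.
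\end{proof}

\section{Counting poles at infinity}\label{sec:upper}

This section proves half of Theorem \ref{thm:main}. No assumption on the $b_i$ is needed.

\begin{prop}\label{prop:upper}
The mass of $\mu$ is finite, and $\limsup_{\bn\to\infty}2\gen(C_\bn)/(nd^n)\leq\mu(\La)$.
\end{prop}

Choose the affine coordinate on $\pu$ so that no $b_i$ is identically $\infty$ on $\La$, or on one of the countably many components of the curves $C_\bn$. Put $\Phi_i=a_{i,n_i}-b_i$. The rational map $\Phi=(\Phi_1,\ldots,\Phi_k)$ to $\cc^k$ is regular at the general point of each component of $C_\bn$. If $\Phi$ is not dominant then $C_\bn$ is empty, so we assume that it is.

Fix a dense affine open set $\La_0\subset\La$, embedded as a closed subvariety of some $\cc^N$. We choose it so that the $b_i$ are finite on $\La_0$, the lifts $F$ and $\tilde a_i$ are regular, and there are regular functions $x_0,\ldots,x_k$ such that $dx=dx_0\wedge\cdots\wedge dx_k$ does not vanish. For general $t\in\cc^k$, the fiber $\Gamma_t=\La_0\cap\Phi^{-1}(t)$ is a smooth curve along which $\Phi$ is a submersion. Its genus $\gen^*$ does not depend on $t$, and its degree is $O(d^n)$ by B\'ezout's theorem.

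\begin{lem}\label{lem:special}
$\gen(C_\bn)\leq\gen^*$.
\end{lem}

\begin{proof}
Let $\Delta\subset\cc^k$ be a general line through $0$. Each component of $C_\bn$ lies in the closure of an irreducible component of $\Phi^{-1}(\Delta)$. By dimension theory, the latter is a surface dominating $\Delta$. Let $S$ be a smooth projective model of the disjoint union of these surfaces, on which $\Phi$ is a morphism to $\overline\Delta$. General fibers of $\Phi$ have no one-dimensional component in $\La\setminus\La_0$, so the general fiber of $S$ has genus at most $\gen^*$.

Distinct components of $C_\bn$ are dominated by distinct components of the fiber of $S$ over $0$. It remains to recall that the genus of a special fiber is at most that of the general one. Indeed, after Stein factorization, $h^1(\mathcal O)$ is the same for all fibers, and $H^1(\mathcal O)$ of a fiber surjects onto that of the normalization of its reduction.
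\end{proof}

Let $\kappa=1+\frac12\log(1+\norm\la^2)$. Regular functions on $\La_0$ are $O(e^{C\kappa})$, and the Nullstellensatz gives
$$\abs{G_0}+\abs{G(\la,\tilde a_i)}+\abs L\leq C\kappa.$$
Let $Y$ be $\La_0$ or $\La_0\times\pu$. A \emph{weight} on $\La_0$ is a continuous psh function. A weight of degree $\delta$ on $\La_0\times\pu$ is a continuous psh function $u(\la,Z)$ with $u(\la,cZ)=u(\la,Z)+\delta\log\abs c$. The following comparison principle is classical.

\begin{lem}\label{lem:comparison}
Let $S$ be a positive closed current of bidimension $(1,1)$ on $Y$, and let $u,u'$ be weights of the same degree with $u\leq u'+C\kappa$. Then
$$\int_Ydd^cu\wedge S\leq\int_Y\big(dd^cu'+(C+1)dd^c\kappa\big)\wedge S.$$
\end{lem}

\begin{proof}
The weight $\max(u+r,u'+(C+1)\kappa)$ equals its second argument outside a compact set. It equals its first argument on any given compact set when $r$ is large. Apply Stokes' theorem and let $r\to\infty$.
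\end{proof}

Apply this to each factor of a product of $\dim Y$ currents whose weights are bounded above by $\delta\log\norm Z+C\kappa$. We see that the product has finite mass, bounded in terms of the constants $\delta$ and $C$. In particular $\mu(\La)=\mu(\La_0)<\infty$.

For $q\geq1$, consider the weight
$$U_q=\max\big(\log\abs{d^{-q}\Jac F^q},\,(2d^q-2)G\big),$$
and put $\Theta_q=dd^cU_q$ and $\varphi_q=U_q-(2d^q-2)G$. By \eqref{eq:jac},
$$\varphi_q=\big(\log(f^q)^\#+2G_0-2G_0\circ f^q\big)^+ .$$
In other words, $\varphi_q$ is $\log^+$ of the norm of $(f^q)'$ for the spherical metric multiplied by $e^{-2G_0}$. Let $L_q(\la)=\int\varphi_q\,d\mu_\la$. Since $\hT\wedge\hT=0$, the direct image of $\Theta_q\wedge\hT$ on $\La_0$ is $dd^cL_q$. So $L_q$ is a weight.

\begin{lem}\label{lem:Lq}
$L_q\leq qL+C\kappa$, with $C$ independent of $q$.
\end{lem}

\begin{proof}
Fix $\la$, and write $h=\log(f^q)^\#=h^+-h^-$. As $\int h\,d\mu_\la=qL$, it is enough to show that $\int h^-d\mu_\la\leq C\kappa$. Both $dd^ch$ and $dd^ch^+$ are bounded below by $-2(f^q)^*\omega$, so $dd^ch^-$ has total variation at most $8d^q$. Now $\mu_\la=d^{-q}e^{2h}\omega+d^{-q}dd^c(G_0\circ f^q)$ and $h^-e^{2h}\leq1$. Hence $\int h^-d\mu_\la\leq1+8\sup_z\abs{G_0(\la,z)}$.
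\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Fix $q$. Below, $C$ is independent of $q$ and $\bn$, and $C_q$ is independent of $\bn$. For each $i$, the index $s$ runs over the multiples of $q$ with $0\leq s\leq n_i-q$. We have
$$da_{i,s+q}=(f^q)'(a_{i,s})\,da_{i,s}+\partial_\la f^q(a_{i,s}),$$
and the last term has norm at most $e^{C_q\kappa}$ in the frame $(dx_j)$. Iterating this relation in the modified metric gives
\begin{equation}\label{eq:chain}
\log(1+\norm{da_{i,n_i}})\leq\sum_s\varphi_q(\la,a_{i,s})+C_q\kappa+\log n.
\end{equation}

Define a vector field $X$ on $\Gamma_t$ by $\iota_Xdx=d\Phi_1\wedge\cdots\wedge d\Phi_k$. It is tangent to $\Gamma_t$ and has no zeros. Therefore the sum of its pole orders at the punctures equals the sum of $2\gen-2$ over the components of $\Gamma_t$.

Let $w$ be a local coordinate at a puncture $p$. For a function $u$ near $p$, let $\slope_p(u)$ be the limit, as $r\to0$, of the mean of $u$ on $\{\abs w=r\}$ divided by $\log(1/r)$. If $u$ is subharmonic on $\Gamma_t$ and $u=O(\kappa)$, then $\sum_p\slope_p(u)=\int_{\Gamma_t}dd^cu$. In particular $\sum_p\slope_p(\kappa)=\deg\Gamma_t$.

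Write $X=X(w)\partial_w$, and choose a coordinate function $\xi$ of $\cc^N$ with a pole at $p$. Near $p$,
$$\abs{X(w)}\leq\abs{d\xi(X)}\leq C(t)\,e^{C\kappa}\prod_i(1+\norm{da_{i,n_i}}).$$
We insert \eqref{eq:chain}, take slopes and sum over $p$. The function $\varphi_q(\la,a_{i,s})$ is the difference of $u_{i,s}:=U_q(\la,\tilde a_{i,s})$ and a subharmonic function, both $O(\kappa)$. The number of components of $\Gamma_t$ is $O(d^n)$. So we obtain
$$2\gen^*\leq C_qd^n+\sum_{i,s}\int_{\Gamma_t}dd^cu_{i,s}.$$
Averaging over $t$ yields
\begin{equation}\label{eq:average}
\frac{2\gen^*}{d^n}\leq C_q+\sum_{i,s}\int_{\La_0}dd^cu_{i,s}\wedge d^{-n_i}\Phi_i^*\omega\wedge R_i,\qquad R_i=\bigwedge_{i'\neq i}d^{-n_{i'}}\Phi_{i'}^*\omega .
\end{equation}

The form $\Phi_i^*\omega$ has a weight bounded above by $d^{n_i}G(\la,\tilde a_i)+C\kappa$, and $u_{i,s}\leq C_qd^s\kappa$. By Lemma \ref{lem:comparison}, the term of index $(i,s)$ in \eqref{eq:average} is at most
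$$\int_{\La_0}dd^cu_{i,s}\wedge T_i\wedge R_i+C_qd^{s-n_i}
=d^{-s}\int_{\La_0\times\pu}[z=a_{i,s}]\wedge\Theta_q\wedge\hT\wedge R_i+C_qd^{s-n_i}.$$
The graph $[z=a_{i,s}]$ has potential $u=\log\abs{Z\wedge\tilde a_{i,s}}$, and $u\leq u'+C\kappa$, where $u'=G(\la,Z)+d^sG(\la,\tilde a_i)$. We apply Lemma \ref{lem:comparison} to $\max(u,u'-r)$ and let $r\to\infty$. Since $dd^cu'=\hT+d^sT_i$ and $\hT\wedge\hT=0$, the term is at most
$$\int_{\La_0\times\pu}\Theta_q\wedge\hT\wedge T_i\wedge R_i+C_q(d^{-s}+d^{s-n_i}).$$
Finally, by Lemmas \ref{lem:Lq} and \ref{lem:comparison}, this last integral satisfies
$$\int_{\La_0}dd^cL_q\wedge T_i\wedge R_i\leq q\int_{\La_0}\tbif\wedge T_i\wedge R_i+C\leq q\big(\mu(\La)+Cd^{-\min n_{i'}}\big)+C.$$
There are at most $n/q$ pairs $(i,s)$. Hence $\limsup2\gen^*/(nd^n)\leq\mu(\La)+C/q$. We conclude by letting $q\to\infty$ and using Lemma \ref{lem:special}.
\end{proof}

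\section{Transversality at exponentially small scales}\label{sec:transversality}

This section is local. We are given a ball $U\subset\cc^{k+1}$ and, in a neighborhood of $\overline U$, a holomorphic family $(f_\la)$, marked points $y_0,\ldots,y_k$, and holomorphic functions $p_0,\ldots,p_k$ with values in $\cc\subset\pu$. We assume that no iterate $y_{i,s}$ is persistently critical and that no $p_i$ is persistently postcritical. Put $\mu'=T_{y_0}\wedge\cdots\wedge T_{y_k}$, and fix a test function $0\leq\chi\leq1$ on $U$.

Let $A\geq d$ bound the first derivatives of $(\la,z)\mapsto f_\la(z)$, and put $K=6+9\log A/\log d$. Fix $0<\e<1$ and $0<\eta<\frac\e{20}\log d$. For large $n$, set
$$\sigma=e^{-K\eta n},\qquad\rho=\sigma^{14}.$$
Consider integers $m_0,\ldots,m_k\in[\e n,n]$, with sum $m$. All estimates will be uniform in these integers. Define
$$\Psi_i=y_{i,m_i}-p_i,\qquad\tau_i=\big((f^{m_i})'(y_i)\big)^{-1}d\Psi_i,$$
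and let $\Psi=(\Psi_0,\ldots,\Psi_k)$ and $\tau=(\tau_0,\ldots,\tau_k)$. Where it is defined, $\tau(\la)$ is a linear map from $\cc^{k+1}$ to $\bigoplus_iT_{y_i(\la)}\pu$.

We call $\la$ \emph{regular} if $\abs{\Psi_i(\la)}\leq\rho$ for all $i$, and
\begin{itemize}
\item[(R1)] $(f^{t-s})^\#(y_{i,s})\geq d^{(t-s)/2}e^{-\eta n}$ for all $i$ and all $0\leq s\leq t\leq m_i$;
\item[(R2)] $\tau$ is invertible and $\norm{\tau^{-1}}\leq\sigma^{-1}$.
\end{itemize}
If $\abs{\Psi_i}\leq\rho$ and (R1) holds, then the chain rule gives, for $0\leq s\leq m_i$,
\begin{equation}\label{eq:tail}
\norm{(f^s)'(y_i)\,\tau_i-dy_{i,s}}\leq C\sum_{t=s}^{m_i}\frac1{(f^{t-s})^\#(y_{i,s})}\leq Ce^{\eta n}.
\end{equation}
In particular $\norm\tau\leq\sigma^{-1}$ for large $n$.

We now spread the targets. Let $\omega_\rho$ be the image under $z\mapsto\rho z$ of a fixed smooth probability measure with compact support in the unit disk, and put
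$$M=\bigwedge_{i=0}^kd^{-m_i}\Psi_i^*\omega_\rho.$$
Since $\omega_\rho-\omega$ has a potential of size $O(\log(1/\rho))$, we have
\begin{equation}\label{eq:spread}
d^{-m_i}\Psi_i^*\omega_\rho=T_{y_i}+dd^c\big(O(d^{-m_i}\log(1/\rho))\big).
\end{equation}
So these forms have uniformly bounded potentials, and $M\to\mu'$ weakly as $n\to\infty$.

\begin{thm}\label{thm:regular}
The $\chi M$-measure of the set of non-regular parameters tends to $0$ as $n\to\infty$.
\end{thm}

Theorem \ref{thm:regular} is a finite-time counterpart of almost-everywhere results on bifurcation measures. The exponent $\frac12\log d$ comes from a volume estimate, as in \cite{bd,dgv}. Testing the orbit at one time against a smooth form taken at a later time, and doing so with a function that detects small singular values, is the method of Bianchi and He \cite{bh}. We need the statement for $M$ rather than $\mu'$, so we give a full proof.

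\begin{proof}
\emph{Condition} (R1). Fix $i$ and write $y=y_i$. Write $M=d^{-m_i}\Psi_i^*\omega_\rho\wedge R$. For $q,s\geq1$ with $s+q\leq m_i$, put
$$h_s=\log(f^q)^\#(y_s),\qquad u_s=\min\big(s^2,(\tfrac q2\log d-h_s)^+\big).$$
We claim that, with $C$ independent of $q$,
\begin{equation}\label{eq:block}
\int\chi u_s\,dM\leq C\big(1+d^{s+q-m_i}\log(1/\rho)\big)+C_qs^2d^{-s}.
\end{equation}
Indeed, $u_s=\max(h_s,\frac q2\log d)-\max(h_s,\frac q2\log d-s^2)$. By \eqref{eq:jac}, adding $2\log\norm{\tilde y_{s+q}}$ to both terms turns them into continuous psh functions bounded by $Cd^{s+q}$. By Lemma \ref{lem:transfer}, \eqref{eq:pot} and \eqref{eq:spread}, we may therefore replace $M$ by $d^{-s-q}y_{s+q}^*\omega\wedge R$, at the cost of the first term on the right of \eqref{eq:block}. Next,
$$y_{s+q}^*\omega\leq2e^{2h_s}\,y_s^*\omega+C_q\,dd^c\norm\la^2\qquad\text{and}\qquad u_se^{2h_s}\leq d^q .$$
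The measures $d^{-s}y_s^*\omega\wedge R$ and $dd^c\norm\la^2\wedge R$ have bounded mass on $\supp\chi$, and \eqref{eq:block} follows.

Let $\e'>0$. We choose large integers $q$ and $l$, and then $J$ so large that $C_qs^2d^{-s}\leq1$ for $s\geq J$. Let $\mathcal I$ be the set of $s\geq J$ such that $s\equiv m_i-l\pmod q$ and $s+q\leq m_i-l$. By \eqref{eq:block} and Markov's inequality,
$$(\chi M)\Big(\sum_{s\in\mathcal I}u_s>\frac{\eta n}2\Big)\leq\frac C{q\eta}+CKd^{-l},\qquad
(\chi M)\big(u_s=s^2\text{ for some }s\in\mathcal I\big)\leq\frac CJ+o(1).$$
We fix $q$, $l$ and $J$ so that both are less than $\e'$ for large $n$. Outside these two sets, $h_s\geq\frac q2\log d-u_s$ for all $s\in\mathcal I$, and the total loss $\sum u_s$ is at most $\eta n/2$.

It remains to control the two ends of the orbit. Consider the parameters for which some $y_s$ with $s<J+q$ is critical, or $p_i$ is a critical value of $f^l$. They form a proper analytic subset, which is $\mu'$-negligible. As $M\to\mu'$, this subset has a fixed neighborhood of $\chi M$-measure less than $\e'$ for large $n$. On the rest of $\supp(\chi M)$, the numbers $f^\#(y_s)$ are bounded below independently of $n$ for $s<J+q$. The same is true for $m_i-l\leq s<m_i$, because $\abs{y_{m_i}-p_i}\leq\rho$.

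Finally, the derivative along part of a block $[s,s+q)$ is at least $A^{-q}e^{h_s}$. Thus, outside a set of measure $3\e'$, we get $(f^{t-s})^\#(y_s)\geq c\,d^{(t-s)/2}e^{-\eta n/2}$ for all $0\leq s\leq t\leq m_i$, with $c>0$ independent of $n$. This implies (R1) for large $n$.

\medskip

\emph{Condition} (R2). Let $s=\lceil8\eta n/\log d\rceil$, $s'=s+\lfloor\sqrt s\rfloor$ and $r=d^{s/4}$. Then $r\geq e^{2\eta n}$, and $s'\leq\e n/2$ for large $n$. Let $\alpha_0\geq\cdots\geq\alpha_k$ be the singular values of $(dy_{0,s},\ldots,dy_{k,s})$, and let $\alpha_j'$ be the corresponding values at time $s'$. Put
$$N(r)=\prod_{j=0}^k(\alpha_j^2+r^2)=\sum_{I\subset\{0,\ldots,k\}}r^{2(k+1-\abs I)}\Big\Vert\bigwedge_{i\in I}dy_{i,s}\Big\Vert^2,\qquad\psi=\log\frac{N(2r)}{N(r)}.$$
Then $0\leq\psi\leq C\min(1,r^2/\alpha_k^2)$, and $\psi\geq\log(5/2)$ where $\alpha_k\leq r$.

The function $N(r)\prod_i\norm{\tilde y_{i,s}}^4$ is a positive sum of squared moduli of holomorphic functions. So $\psi$ is the difference of two continuous psh functions bounded by $Cd^s$. Applying Lemma \ref{lem:transfer} to each factor of $M$ in turn, we find
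$$\int\chi\psi\,dM=\int\chi\psi\bigwedge_id^{-s'}y_{i,s'}^*\omega+O\big(d^{s-s'}+nd^{s-\e n}\big).$$
The measure on the right has density $Cd^{-(k+1)s'}(\alpha_0'\cdots\alpha_k')^2$ with respect to Lebesgue measure. The chain rule gives $\alpha_k'\leq e^{C\sqrt s}(\alpha_k+1)$, hence $\psi\,\alpha_k'^2\leq Ce^{C\sqrt s}r^2$. Moreover,
$$\int\chi\,(\alpha_0'\cdots\alpha_{k-1}')^2\,d\mathrm{Leb}\leq C\sum_{\abs I=k}\int\chi\,dd^c\norm\la^2\wedge\bigwedge_{i\in I}y_{i,s'}^*\omega\leq Cd^{ks'}.$$
Therefore $\int\chi\psi\,dM\leq Ce^{C\sqrt s}d^{-s/2}+o(1)$, which tends to $0$.

So $\alpha_k>r$ outside a set of measure $o(1)$. If (R1) also holds, then \eqref{eq:tail} shows that the map with components $(f^s)'(y_i)\tau_i$ has least singular value at least $r-Ce^{\eta n}\geq1$. That of $\tau$ is then at least $A^{-s}\geq\sigma$.
\end{proof}

We now move from a regular parameter $\la_1\in\supp\chi$ to an exact solution of $\Psi=0$. The first step is a standard shadowing argument (compare \cite{agmv}).

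\begin{lem}\label{lem:branch}
Let $r=e^{-5\eta n}$. For large $n$ and each $i$, there is a holomorphic map $h_i(\la,w)$, defined for $\norm{\la-\la_1}<r$ and $\dist(w,y_{i,m_i}(\la_1))<r$, such that
$$f_\la^{m_i}(h_i(\la,w))=w,\qquad h_i(\la_1,y_{i,m_i}(\la_1))=y_i(\la_1),\qquad\norm{\partial_wh_i}\leq2e^{\eta n}d^{-m_i/2}.$$
For $s<m_i$, the point $f_\la^s(h_i(\la,w))$ lies within $e^{-3\eta n}$ of $y_{i,s}(\la_1)$, and $f_\la^\#\geq\frac12e^{-\eta n}$ at this point.
\end{lem}

\begin{proof}
Put $z_s=y_{i,s}(\la_1)$ and $D_s=f_{\la_1}^\#(z_s)\geq e^{-\eta n}$. For $\norm{\la-\la_1}<r$, the map $f_\la$ is injective on the disk of center $z_s$ and radius $e^{-3\eta n}$. Its derivative there has norm $D_s(1+O(e^{-2\eta n}))$.

Starting from $w_{m_i}=w$, let $w_s$ be the preimage of $w_{s+1}$ in this disk, and put $\delta_s=\dist(w_s,z_s)$. The point $w_s$ exists and satisfies
$$\delta_s\leq(1+Ce^{-2\eta n})\,D_s^{-1}(\delta_{s+1}+Ar),$$
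provided the right-hand side is less than $e^{-3\eta n}$. By (R1) and descending induction, this right-hand side is at most
$$Cr\sum_{t=s+1}^{m_i}(D_s\cdots D_{t-1})^{-1}\leq Ce^{-4\eta n}.$$
So the construction goes through, and we set $h_i(\la,w)=w_0$.
\end{proof}

After a rotation of the sphere, take an affine chart centered at $y_i(\la_1)$, and define in this chart
$$H_i(\la,\xi_i)=y_i(\la)-h_i(\la,p_i(\la)+\xi_i),\qquad\norm{\la-\la_1}<\sigma,\quad\abs{\xi_i}<\sigma.$$
These functions are bounded by $1$, and $H_i(\la,\xi_i)=0$ implies $\Psi_i(\la)=\xi_i$. At the point $(\la_1,\Psi(\la_1))$, the map $H=(H_0,\ldots,H_k)$ vanishes and $d_\la H=\tau$, where from now on $\tau=\tau(\la_1)$. By the Cauchy estimates,
\begin{equation}\label{eq:H}
H(\la_1,\xi)=O(\sigma^{13}),\qquad d_\la H(\la,\xi)=\tau+O(\sigma^5)\qquad\text{for }\norm{\la-\la_1}\leq\sigma^7,\ \abs{\xi_i}<2\rho .
\end{equation}
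By (R2), the map $\la\mapsto\la-\tau^{-1}H(\la,\xi)$ is then a contraction of the ball $\{\norm{\la-\la_1}\leq\sigma^7\}$. Hence $H(\cdot,\xi)$ has a unique zero in this ball, which depends holomorphically on $\xi$, and
\begin{equation}\label{eq:inverse}
(d_\la H)^{-1}=\tau^{-1}+O(\sigma^3).
\end{equation}
These conclusions hold for any holomorphic map satisfying \eqref{eq:H}. For $H$ itself, we denote the zero by $S_{\la_1}(\xi)$. Thus $S_{\la_1}$ is a section of $\Psi$ over the polydisk of radius $2\rho$, and it passes through $\la_1$.

\begin{cor}\label{cor:count}
There is a set $\mathcal S\subset\supp\chi$ of $O(d^m)$ regular parameters such that the points $S_{\la_1}(0)$, $\la_1\in\mathcal S$, are distinct and
$$\sum_{\la_1\in\mathcal S}\chi(\la_1)\geq d^m\Big(\int\chi\,d\mu'-o(1)\Big).$$
\end{cor}

\begin{proof}
The map $\Psi$ is a local biholomorphism along the image of a section. So two sections over the polydisk either coincide or have disjoint images. Choose one $\la_1$ for each of the sections obtained above. Each image has $M$-measure $d^{-m}$ and diameter at most $2\sigma^7$, and together the images cover the regular parameters of $\supp\chi$. Now apply Theorem \ref{thm:regular} and the convergence $M\to\mu'$.
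\end{proof}

\section{Passing near a critical point}\label{sec:main}

We return to the setting of the introduction.

\begin{prop}\label{prop:lower}
Assume that $\La\subset\cc^N$ is affine and that no $b_i$ is persistently postcritical. Then for almost every $\ell$, and every continuous $\chi\geq0$ with compact support,
$$\liminf_{\bn\to\infty}\frac1{nd^n}\int\chi\,dR_\bn(\ell)\geq\int\chi\,d\mu.$$
\end{prop}

\begin{proof}
If some $a_i$ is persistently preperiodic then $\mu=0$ and there is nothing to prove. Otherwise only finitely many iterates of $a_i$ are persistently critical. Replacing $a_i$ by $a_{i,s}$ and $n_i$ by $n_i-s$ leaves the curve unchanged, and multiplies $nd^n\mu$ by $1+o(1)$. So we may assume that no iterate of any $a_i$ is persistently critical.

\medskip

We first organize the critical points. Outside a proper subvariety, they can be marked on small balls, with disjoint graphs and constant local degrees. On such a ball, discard those which are persistently preperiodic. Call two of the others equivalent if their forward orbits persistently meet. For each class, choose a marked point $v$ such that every $c$ in the class satisfies $c_{\nu_c}=v$ for some $\nu_c\geq1$. Since $v$ is not persistently preperiodic, $\nu_c$ is unique, and no $v_s$ with $s\geq0$ is persistently critical. Fix $\nu\geq\max\nu_c$.

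Remove a further proper analytic subset and pass to a smaller ball $U$. Then, near $\overline U$, each $f^{-\nu}(v)$ consists of marked points $p$ with disjoint graphs, at which $f^\nu$ has constant local degree $e_p$. Each $f^t(p)$ with $0\leq t<\nu$ is then either a marked critical point or nowhere critical. No $p$ is persistently postcritical, because $\nu\geq\max\nu_c$. We choose the affine coordinate so that the $p$ and the $b_i$ are finite on $\overline U$, shrinking $U$ if necessary.

The ramification divisor of $f^\nu$ is the sum of the pullbacks of that of $f$ under $f^t$, for $0\leq t<\nu$. Hence $\sum_p(e_p-1)=\sum_c(e_c-1)d^{\nu-\nu_c}$, where $p$ runs over $f^{-\nu}(v)$ and $c$ over the class of $v$. As $T_v=d^{\nu_c}T_c$, formula \eqref{eq:demarco} becomes
\begin{equation}\label{eq:classes}
\tbif=d^{-\nu}\sum_v\sum_{p\in f^{-\nu}(v)}(e_p-1)\,T_v\qquad\text{on }U.
\end{equation}
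Such balls $U$ cover a set of full $\mu$-measure. By partitions of unity and a countable density argument, it is enough to treat one test function $0\leq\chi\leq1$ supported in $U$.

\medskip

Fix $\e>0$ with $n_i\geq3\e n$ for all $i$. Then fix $\eta$ as in \S\ref{sec:transversality}, so small that
\begin{equation}\label{eq:eta}
14\,d^\nu K\eta<\frac\e2\log d .
\end{equation}
A \emph{cut} is a quadruple $(i,j,v,p)$, where $1\leq i\leq k$, $\e n\leq j\leq n_i-\nu-\e n$, $p\in f^{-\nu}(v)$ and $e:=e_p\geq2$. Given a cut, we apply \S\ref{sec:transversality} to
$$(y_0,p_0,m_0)=(v,b_i,n_i-j-\nu),\qquad(y_i,p_i,m_i)=(a_i,p,j),$$
and to $(y_{i'},p_{i'},m_{i'})=(a_{i'},b_{i'},n_{i'})$ for $i'\neq0,i$. Here $m=n-\nu$ and $\mu'=T_v\wedge T_1\wedge\cdots\wedge T_k$. Let $\la_1$ belong to the set $\mathcal S$ of Corollary \ref{cor:count}.

In the chart centered at $v(\la_1)$, for $\norm{\la-\la_1}<\sigma$ and $\abs\xi<\sigma$, we have
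$$f_\la^\nu(p(\la)+\xi)=v(\la)+\xi^e\theta(\la,\xi).$$
The functions $\theta$ and $1/\theta$ and their derivatives are uniformly bounded. Consider the following system, in which $\xi$ is a single complex variable:
\begin{equation}\label{eq:system}
H_0(\la,0)+\xi^e\theta(\la,\xi)=0,\qquad H_i(\la,\xi)=0,\qquad H_{i'}(\la,0)=0\quad(i'\neq0,i).
\end{equation}
Its left-hand side satisfies \eqref{eq:H}. So it has a holomorphic solution $\la(\xi)$ for $\abs\xi<2\rho$, with $\la(0)=S_{\la_1}(0)$. At the parameter $\la(\xi)$ we have
$$a_{i,j}=p+\xi,\qquad a_{i,j+\nu}=h_0(\la,b_i),\qquad\text{hence}\quad a_{i,n_i}=b_i,$$
and also $a_{i',n_{i'}}=b_{i'}$ for $i'\neq i$.

Conversely, let $\la$ be close to $\la(0)$ and satisfy the $k$ equations defining $C_\bn$. Since the $h_{i'}$ are local inverses, $\la$ solves \eqref{eq:system} with $\xi=a_{i,j}-p$. So our disk lies in a one-dimensional component. It is embedded, because the function $a_{i,j}-p$ recovers $\xi$, and it lifts to the normalization of $C_\bn$.

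\medskip

We next find critical points of $\ell$ on this disk. Let $E_0(\xi),\ldots,E_k(\xi)$ be the columns of the inverse of the $\la$-derivative of \eqref{eq:system} at $(\la(\xi),\xi)$, and let $E$ be the column of index $0$ of $\tau^{-1}$. Then $\norm E\geq\sigma$. By \eqref{eq:inverse}, $E_0(\xi)=E+O(\sigma^3)$ and $\norm{E_i(\xi)}\leq2\sigma^{-1}$. Differentiating \eqref{eq:system} gives
\begin{equation}\label{eq:derivative}
(\ell\circ\la)'(\xi)=-\xi^{e-1}(e\theta+\xi\partial_\xi\theta)\,d\ell(E_0(\xi))-\partial_\xi H_i\;d\ell(E_i(\xi)).
\end{equation}

Call the disk \emph{admissible} for $\ell$ if $\abs{d\ell_{\la_1}(E)}\geq\sigma\norm E$. In that case $\abs{d\ell(E_0(\xi))}\geq\sigma^2/2$ throughout the disk, for large $n$. The first term of \eqref{eq:derivative} then vanishes only at $0$, to order $e-1$, and its modulus is at least $c\rho^{e-1}\sigma^2$ on $\{\abs\xi=\rho\}$. By Lemma \ref{lem:branch}, the second term is $O(\sigma^{-2}d^{-\e n/2})$. Since $e\leq d^\nu$, condition \eqref{eq:eta} makes the second term smaller than the first on this circle. By Rouch\'e's theorem, $\ell$ has $e_p-1$ critical points on the disk, counted with multiplicity.

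Let $\ell$ vary in a fixed ball of linear forms. A given disk is non-admissible for a set of $\ell$ of measure $O(\sigma^2)$, and there are $O(nd^n)$ disks in total. So the set of $\ell$ with more than $\sigma nd^n$ non-admissible disks has measure $O(\sigma)$. This is summable over $\bn$. By the Borel--Cantelli lemma, for almost every $\ell$ only $o(nd^n)$ disks are non-admissible.

\medskip

It remains to check that the disks are disjoint in the normalization of $C_\bn$. Two disks with the same cut are sections of the same function $a_{i,j}-p$, and they have distinct centers. Hence they are disjoint.

On the other hand, any point of a disk determines the cut. To see this, consider the pairs $(i',s)$, with $s<n_{i'}$, for which $f^\#(a_{i',s})<e^{-2\eta n}$. By Lemma \ref{lem:branch} and the choice of $U$, these are exactly the pairs $(i,j+t)$ such that $0\leq t<\nu$ and $f^t(p)$ is critical. There is at least one, since $e_p\geq2$, so $i$ is determined. For the largest such $s$, the point $a_{i,s}$ is within $O(\rho)$ of a unique marked critical point $c$. The class of $c$ gives $v$, and $j=s+\nu_c-\nu$. Finally $p$ is the point of $f^{-\nu}(v)$ nearest to $a_{i,j}$.

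We now add up the contributions. The number of pairs $(i,j)$ is $(1-2k\e)n+O(1)$, and $\chi$ varies by $o(1)$ on each disk. By Corollary \ref{cor:count} and \eqref{eq:classes},
\begin{align*}
\int\chi\,dR_\bn(\ell)&\geq(1-2k\e)\,n\sum_{v,p}(e_p-1)\,d^{n-\nu}\int\chi\,T_v\wedge T_1\wedge\cdots\wedge T_k-o(nd^n)\\
&=(1-2k\e)\,nd^n\int\chi\,d\mu-o(nd^n).
\end{align*}
We conclude by letting $\e\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:local}]
Suppose first that $\La$ is affine, and take $\ell$ as in Proposition \ref{prop:lower}. By B\'ezout's theorem $\deg C_\bn=O(d^n)$. So the Riemann--Hurwitz formula gives $R_\bn(\ell)(\La)\leq2\gen(C_\bn)+O(d^n)$. By Propositions \ref{prop:lower} and \ref{prop:upper},
$$\mu(\La)\leq\liminf\frac{R_\bn(\ell)(\La)}{nd^n}\leq\liminf\frac{2\gen(C_\bn)}{nd^n}\leq\limsup\frac{2\gen(C_\bn)}{nd^n}\leq\mu(\La).$$
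This proves Theorem \ref{thm:main} in the affine case. Every cluster value of $(nd^n)^{-1}R_\bn(\ell)$ dominates $\mu$ and has mass at most $\mu(\La)$, so it equals $\mu$. This is Theorem \ref{thm:local}.

For general $\La$, the upper bound is Proposition \ref{prop:upper}. The lower bound follows by restricting to a dense affine open set, which preserves the mass of $\mu$ and does not increase the genus.
\end{proof}

\section{The classical curves}\label{sec:examples}

Let $\mathcal M_d$ be the moduli space of rational maps of degree $d$, and let $\mubif=(dd^cL)^{2d-2}$ be its bifurcation measure.

\begin{proof}[Proof of Corollary \ref{cor:per}]
Let $\La=\{(\alpha,\gamma)\in\cc^2,\ \alpha\neq\gamma\}$ and $f(z)=(\alpha z^2+1)/(\gamma z^2+1)$. The critical points are $0$ and $\infty$. A quadratic map with marked critical points $c,c'$ such that $f(c)\notin\{c,c'\}$ is conjugate to a unique member of this family, with $c=0$. Thus $\La\to\mathcal M_2$ is generically two-to-one.

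Take $a_1=b_1=0$. The map $z^2+1$ shows that $0$ is not persistently postcritical. We have $\mu=T_0\wedge T_\infty=\frac12\tbif^2$, so $\mu(\La)=\mubif(\mathcal M_2)$. By \cite{gov}, which relies on \cite{kr},
$$\mubif(\mathcal M_2)=\frac13-\frac18\sum_{q\geq1}\frac{\phi(q)}{(2^q-1)^2}.$$
By Thurston's rigidity theorem \cite{dh}, only countably many classes have two periodic critical points. Hence $C_n$ maps birationally onto the union of the curves $\Per_{n'}(0)$ with $n'\mid n$ and $n'>1$. By Theorem \ref{thm:main}, the proper divisors of $n$ contribute $O(n2^{n/2})$ to the genus. The result follows from the same theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dynatomic}]
Take $\La=B\times\pu$ and $a_1(t,z)=b_1(t,z)=z$. Then $T_1=\hT$ has mass $1$ on each fiber, so $\mu(\La)=\int_B\tbif$. The curve $C_n$ is the union of the $Y_{n'}$ with $n'\mid n$, and the proper divisors are again negligible. If $\tbif=0$, the family is stable \cite{demarco}. By McMullen's theorem \cite{mcmullen}, a stable algebraic family is isotrivial or consists of flexible Latt\`es maps.
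\end{proof}

In higher degree, we can make all critical points but one periodic.

\begin{cor}\label{cor:higher}
Let $d\geq3$.
\begin{enumerate}
\item Let $\La$ be the space of conjugacy classes of rational maps of degree $d$ with distinct marked critical points $c_1,\ldots,c_{2d-2}$. Let $C_\bn$ be defined by $f^{n_i}(c_i)=c_i$ for $1\leq i\leq2d-3$. Then $\gen(C_\bn)\sim\frac12\mubif(\mathcal M_d)\,nd^n$ as $\bn\to\infty$.
\item For $(c,a)\in\cc^{d-2}\times\cc$, let $P$ be the polynomial with $P'(z)=z\prod_i(z-c_i)$ and $P(0)=a^d$. Let $C_\bn\subset\cc^{d-1}$ be defined by $P^{n_i}(c_i)=c_i$ for $1\leq i\leq d-2$. Then $\gen(C_\bn)\sim\frac12nd^n$ as $\bn\to\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
In both cases the relevant critical points are not persistently postcritical. Since $T_c\wedge T_c=0$, the measure $\mu$ is the product of the bifurcation currents of all the free critical points.

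In the first case, placing $c_1,c_2,c_3$ at $0,1,\infty$ shows that $\La$ is smooth and carries a family. We apply Theorem \ref{thm:main} to each of its components. The map $\La\to\mathcal M_d$ has degree $(2d-2)!$, and $\mu=\tbif^{2d-2}/(2d-2)!$. So $\mu(\La)=\mubif(\mathcal M_d)$, which is positive \cite{bb}. In the second case, $\mu$ is a probability measure \cite[\S6]{df}.
\end{proof}

\begin{rmk}
These values agree with the known exact formulas. For $z^2+c$ we have $\int\tbif=\frac12$, so $\gen(Y_n)\sim n2^{n-2}$, as in \cite{bousch}. For $d=3$, the family in Corollary \ref{cor:higher}(2) is a threefold cover of the monic centered family with a marked critical point. On the latter $\mu$ has mass $\frac13$, which gives $2\gen\sim n3^{n-1}$, in agreement with \cite{bkm}.
\end{rmk}

\end{document}
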